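\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\DeclareMathOperator{\absconv}{absconv}

\begin{document}

\title{Large complemented subspaces of $\ell_1^N$ which are far from $\ell_1^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every small $\delta>0$ there is a projection of norm at most $10$ on some $\ell_1^N$, of rank $n\gr\delta N$, whose kernel is $13$-isomorphic to $\ell_1^{N-n}$ and whose range is at distance at least $\delta^{-c}$ from $\ell_1^n$. The construction gives a quantitative negative answer to the finite-dimensional $P_\lambda$ problem.
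\end{abstract}

\section{Introduction}

Let $E$ be an $n$-dimensional real normed space. Its projection constant $\lambda(E)$ is the least $\lambda$ such that every Banach space containing $E$ admits a projection onto $E$ of norm at most $\lambda$. By the Hahn--Banach theorem,
$$\lambda(E)\ls d(E,\ell_\infty^n),$$
where $d$ is the Banach--Mazur distance. The $P_\lambda$ problem asks whether, conversely, $d(E,\ell_\infty^n)$ is bounded by a function of $\lambda(E)$ alone. It is Problem 23 in the survey of Lassak and Szarek \cite{LS}. In dual form it reads as follows: if $X$ is the range of a projection $P$ of rank $n$ on $\ell_1^N$, is $d(X,\ell_1^n)$ bounded by a function of $\|P\|$? For background on complemented subspaces of $\ell_p^N$ we refer to \cite{JS3}.

By the theorem of Nachbin, Goodner and Kelley \cite{Na,Go,Ke}, $\lambda(E)=1$ forces $E$ to be isometric to $\ell_\infty^n$. Zippin \cite{Zi} showed that this is stable, uniformly in $n$. For general $\lambda(E)$ the answer is positive if $E$ has a $1$-unconditional basis \cite{LP}, and $E$ always contains a good copy of $\ell_\infty^k$ with $k$ proportional to $n$ (see \cite{Bo,JS1}). Zippin's theorem was recently sharpened in \cite{DL}:

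\smallskip

\noindent{\bf Theorem} (Der\k{e}gowska--Lewandowska) {\it If $\lambda(E)<22/21$, then
$$d(E,\ell_\infty^n)\ls\frac{\lambda(E)}{22-21\lambda(E)}.$$}

The dual problem has also been studied under assumptions on the kernel of $P$, by Bourgain and Tzafriri \cite{BT} and by Johnson and Schechtman \cite{JS2}. These papers give conditions on a well-complemented subspace of $\ell_p^N$ which make its complement well isomorphic to $\ell_p^n$.

In this note we show that $X$ can be far from $\ell_1^n$ even when the kernel of $P$ is a good copy of $\ell_1^{N-n}$, and that the distance can grow like a power of $N/n$. The obstruction is the number of vertices needed to approximate the unit ball $B_X$. For $K\gr1$ set
$$h(X,K):=\min\big\{h:\ B_X\subseteq K\absconv\{x_1,\dots,x_h\}\ \text{for some }x_1,\dots,x_h\in B_X\big\}.$$
The letters $c,C,C_0,\dots$ denote positive absolute constants, not always the same.

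\begin{theorem}\label{thm:main}
There is $C>0$ with the following property. Let $K\gr2$, $R\gr K^C$ and $n\gr R^{K^C}$. Then for some $N\ls Rn$ there is a projection $P$ of rank $n$ on $\ell_1^N$, with $\|P\|\ls10$ and $d(\ker P,\ell_1^{N-n})\ls13$, whose range $X$ satisfies
\begin{equation}
h(X,K)\gr R^{1/9}n.
\end{equation}
In particular, $d(X,\ell_1^n)>K$.
\end{theorem}

Three choices of the parameters give the following.

\begin{corollary}\label{cor:main}
\begin{itemize}
\item[\rm(i)] For every $0<\delta<c$ there are $N$ and a $10$-complemented subspace $X$ of $\ell_1^N$, of dimension $n\gr\delta N$, with $d(X,\ell_1^n)\gr\delta^{-c}$.
\item[\rm(ii)] For every $n\gr C$ there is an $n$-dimensional space $E$ with $\lambda(E)\ls10$ and $d(E,\ell_\infty^n)\gr(\log n)^c$.
\item[\rm(iii)] For every $K\gr2$ and $n\gr\exp(K^C)$ there is an $n$-dimensional space $E$ with $\lambda(E)\ls10$ which is not $K$-isomorphic to a subspace of $\ell_\infty^h$ for any $h<n^{1+K^{-C}}$.
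\end{itemize}
\end{corollary}

Part (ii) answers the $P_\lambda$ problem negatively. Part (iii) cannot hold with an exponent larger than $1$ and independent of $K$: we show in Theorem \ref{thm:upper} that about $n^{1+\varepsilon}$ coordinates always suffice, with a distortion depending only on $\varepsilon$ and $\lambda(E)$.

Let us say what is not proved here. One may ask whether $d(X,\ell_1^n)$ is bounded by a function of both $\|P\|$ and $\delta=n/N$. Part (i) shows that such a function must grow at least like a power of $1/\delta$, but we do not decide whether it exists. Nor do we determine the exact dependence on $K$ in (iii).

Section 2 contains the facts about duality, graphs of large girth and Hadamard matrices that we need. In Section 3 we construct the projection and prove Theorem \ref{thm:main}. Section 4 contains the upper bound and some remarks.

\section{Graphs of large girth and Hadamard matrices}

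\noindent{\bf\S2.1. Duality.} Recall that $\lambda(E)$ is the infimum of $\|u\|\|v\|$ over all factorizations $I_E=vu$ through the spaces $\ell_\infty^N$. Hence, if $X$ is the range of a projection $P$ on $\ell_1^N$, then $\lambda(X^*)\ls\|P\|$. By the bipolar theorem, $h(X,K)$ is the least $h$ for which $X^*$ is $K$-isomorphic to a subspace of $\ell_\infty^h$. Thus $h(X,K)>n=\dim X$ implies
$$d(X,\ell_1^n)=d(X^*,\ell_\infty^n)>K.$$
All direct sums below are $\ell_1$-sums. An operator between $\ell_1$-spaces keeps its norm when it is tensored with the identity of another $\ell_1$-space, and we use the same letter for both operators.

\medskip

\noindent{\bf\S2.2. Graphs of large girth.} Erd\H{o}s and Sachs \cite{ES} proved that for $r,g\gr3$ there is a simple $r$-regular graph of girth at least $g$ with at most $4r^g$ vertices. By Petersen's theorem, the edges of a $2a$-regular graph can be split into $a$ spanning $2$-regular subgraphs. Orienting the cycles of these subgraphs, we obtain the following. For a finite alphabet $\mathcal A$ with $|\mathcal A|\gr2$ and an integer $\ell\gr1$, there are a set $\Omega$ with
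\begin{equation}\label{eq:size}
|\Omega|\ls4(2|\mathcal A|)^{4\ell+1}
\end{equation}
and permutations $(\pi_a)_{a\in\mathcal A}$ of $\Omega$, such that the edges $\omega\to\pi_a\omega$ form an orientation of a simple graph of girth greater than $4\ell$. The edge $\omega\to\pi_a\omega$ carries the label $a$. All these properties except \eqref{eq:size} persist for a disjoint union of copies of $\Omega$.

Any $4\ell$ edges form a forest, and a directed walk cannot backtrack. Therefore
\begin{equation}\label{eq:unique}
\text{a directed walk of length at most $2\ell$ is a path, determined by its ends.}
\end{equation}
We call $(\omega,\omega')$ \emph{linked} if there is a directed path of length at most $\ell$, possibly zero, from $\omega$ to $\omega'$. This path is denoted by $[\omega,\omega']$.

\begin{lemma}\label{lem:graph}
Let $\alpha,\beta$ be probability measures on $\Omega$ and let $\varepsilon\in(0,1)$. There is $\Delta\subseteq\Omega$ with $|\Delta|\ls2(\ell+1)^2\varepsilon^{-4}$ such that the linked pairs whose path avoids $\Delta$ have $\alpha\otimes\beta$-measure at most $\varepsilon$.
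\end{lemma}

\begin{proof}
Put $\eta=\varepsilon^4/(2\ell+2)$. Let $\Delta$ consist of those $\zeta$ for which the linked pairs whose path contains $\zeta$ have measure greater than $\eta$. Each path has at most $\ell+1$ vertices, so $|\Delta|\ls(\ell+1)/\eta$.

Let $J$ be the set of linked pairs whose path avoids $\Delta$, and let $p$ be its measure. Choose independently $\omega_1,\omega_2$ with law $\alpha$ and $\omega_1',\omega_2'$ with law $\beta$. By two applications of the Cauchy--Schwarz inequality, all four pairs $(\omega_i,\omega_j')$ lie in $J$ with probability at least $p^4$. In that case the union of the four paths is a tree. If $[\omega_1,\omega_1']$ and $[\omega_2,\omega_2']$ are disjoint, then $[\omega_1,\omega_2']$ and $[\omega_2,\omega_1']$ both contain the segment of the tree which joins them. So in one of these two couples the paths meet. In each couple the two pairs are independent and the first path avoids $\Delta$. Hence $p^4\ls2(\ell+1)\eta=\varepsilon^4$.
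\end{proof}

\noindent{\bf\S2.3. A contraction built from a Hadamard matrix.} Let $q=2^k$ and let $H$ be a $q\times q$ Hadamard matrix. Put $[q]=\{1,\dots,q\}$ and $\Gamma=[q]^2\times\{-1,1\}$, so that $|\Gamma|=2q^2$. Identify $\ell_1^{2q}$ with $\ell_1^q\oplus\ell_1^q$, and define $g:\ell_1(\Gamma)\to\ell_1^{2q}$ and $f:\ell_1^{2q}\to\ell_1(\Gamma)$ by
$$g\,e_{(a,a',s)}=(e_a,s\,e_{a'}),\qquad
f(\xi,\xi')(b,b',t)=\frac{(H\xi)_b+t(H\xi')_{b'}}{2q^2}.$$
Then $\|g\|=2$ and $\|f\|=1$. For $x=(a,a',s)$ and $y=(b,b',t)$, the entries of $T:=fg$ satisfy
\begin{equation}
|T(y,x)|=\frac{1+\Theta(y,x)}{2q^2},\qquad \Theta(y,x):=st\,H_{ba}H_{b'a'}.
\end{equation}
The matrix $(|T(y,x)|)$ is doubly stochastic, so $\|T\|=1$. The sign matrix $\Theta$ is the tensor product of $H\otimes H$ with a $2\times2$ matrix of norm $2$, so its norm on $\ell_2(\Gamma)$ is $2q$.

Let $\Gamma'=\Gamma\times\{0,1\}$. Define a measure $\rho$ on $\Gamma\times\Gamma'$ by
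$$\rho\big(x,(y,1)\big)=\frac{|T(y,x)|}{|\Gamma|},\qquad
\rho\big(x,(y,0)\big)=\frac{\mathbf 1_{\{x=y\}}}{|\Gamma|},$$
and let $\Sigma$ be its support. We speak of pairs of type $1$ and of type $0$. The restriction of $\rho$ to each type is a probability measure. Finally, set
$$\Lambda=10^4(2k+5)^2.$$
The next lemma is a direct product estimate of the kind used for corruption bounds in communication complexity (compare \cite{BPSW}). Its first step is the usual spectral proof of Lindsey's lemma.

\begin{lemma}\label{lem:product}
Let $m$ be a multiple of $4$, and let $\alpha$ and $\beta$ be probability measures on $\Gamma^m$ and $(\Gamma')^m$. There is $Z\subseteq\Sigma^m$ such that
$$\rho^{\otimes m}(Z)\ls(4\Lambda)^mq^{-3m/2}\qquad\text{and}\qquad
(\alpha\otimes\beta)(\Sigma^m\setminus Z)\ls2^{-m/8}.$$
\end{lemma}

\begin{proof}
First let $\alpha$ and $\beta$ be probability measures on $\Gamma$ and $\Gamma'$. We construct $Y\gr0$ on $\Gamma\times\Gamma'$ such that
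\begin{equation}\label{eq:Y}
\int Y\,d\alpha\,d\beta\ls2^{1/8},\qquad Y\in\{1,2\}\ \text{on }\Sigma,\qquad
\rho\{Y=1\}\ls\frac{2\Lambda}{q^2}.
\end{equation}
For $i\gr0$ let
$$I_i=\{x:2^{-i-1}<\alpha(x)\ls2^{-i}\},\qquad J_i=\{y:\beta(y,1)\ls2^i/(\Lambda q^2)\}.$$
For a pair $(x,(y,1))$ put $Y=1+\Theta(y,x)$ if $\alpha(x)=0$ or $(x,y)\in\bigcup_iI_i\times J_i$. Otherwise put $Y=1$. In the latter case $\alpha(x)\beta(y,1)>1/(2\Lambda q^2)$. There are at most $2\Lambda q^2$ such pairs, and their $\rho$-measure is at most $\Lambda/q^2$. The pairs of type $1$ contribute to $\int(Y-1)\,d\alpha\,d\beta$ at most
$$2q\sum_i\|\alpha\mathbf 1_{I_i}\|_2\,\|\beta(\cdot,1)\mathbf 1_{J_i}\|_2
\ls\frac2{\sqrt\Lambda}\sum_i\sqrt{\alpha(I_i)}\ls\frac{2(2k+5)}{\sqrt\Lambda}=\frac1{50},$$
where we used $\alpha(I_i)\ls\min\{1,2^{2k+1-i}\}$.

For a pair $(x,(y,0))$ put $Y=2$ if $x=y$ and $\alpha(x)\ls1/50$, and $Y=1$ otherwise. These pairs contribute at most $1/50$ to $\int(Y-1)\,d\alpha\,d\beta$ and at most $25/q^2$ to $\rho\{Y=1\}$. Since $1.04<2^{1/8}$, we have \eqref{eq:Y}.

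In the general case, let $Y_j$ be the function of the $j$-th pair of coordinates which this construction assigns to the conditional laws
$$\alpha(\,\cdot\mid x_1,\dots,x_{j-1}),\qquad \beta(\,\cdot\mid y_1,\dots,y_{j-1}).$$
If a condition has measure zero, choose the law arbitrarily. Integrating from the last coordinate to the first gives $\int\prod_jY_j\,d\alpha\,d\beta\ls2^{m/8}$.

Let $Z$ be the set of points of $\Sigma^m$ at which $Y_j=1$ for at least $3m/4$ indices $j$. On $\Sigma^m\setminus Z$ we have $\prod_jY_j\gr2^{m/4}$, so Markov's inequality gives the second estimate. For the first, fix the $3m/4$ indices and again sum from the last coordinate to the first. As $\rho$ has total mass $2$,
$$\rho^{\otimes m}(Z)\ls2^m\Big(\frac{2\Lambda}{q^2}\Big)^{3m/4}2^{m/4}\ls(4\Lambda)^mq^{-3m/2}.$$
\end{proof}

\section{Proof of the main result}

The contraction $T$ factors, with constant $2$, through a space whose dimension is $q$ times smaller. We shall use $m$ copies of $T$, each acting on vectors which are almost invariant under the previous stage. The factors $2$ then accumulate in the distance to $\ell_1^n$, but not in the norm of the projection. The scheme is similar to the representation of a Besov space as a complemented subspace of an $\ell_1$-sum of Littlewood--Paley pieces.

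Fix a multiple $m$ of $8$, and put $M=100$ and $\ell=(2M^2)^m-1$. Let $\Omega$ be a graph as in \S2.2, or a disjoint union of copies of it, for the alphabet $\mathcal A=[m]\times\Gamma$. Define
$$L_j=\ell_1\big(\Gamma^j\times[2q]^{m-j}\times\Omega\big),\qquad0\ls j\ls m.$$
Then $\dim L_j=q^jn_0$, where $n_0=(2q)^m|\Omega|$. We write $f_j,g_j,T_j$ for $f,g,T$ acting on the $j$-th coordinate. Let $\Pi_j$ be the isometry induced by the permutation
$$(x,\omega)\mapsto(x,\pi_{(j,x_j)}\omega),$$
and put $A_j=\Pi_jT_j$. Starting from $W_0=I$, define for $1\ls j\ls m$
\begin{equation}
B_j=A_jW_{j-1}^2,\qquad V_j=\frac1M\sum_{t=1}^MB_j^t,\qquad W_j=\frac1{M^2}\sum_{t=1}^{M^2}B_j^t.
\end{equation}
These are three commuting contractions, and they involve only $\Omega$ and the first $j$ coordinates. By telescoping,
\begin{equation}\label{eq:tele}
\|(I-B_j)V_j\|\ls\frac2M,\qquad\|(I-B_j)W_j\|\ls\frac2{M^2},\qquad\|(I-V_j)W_j\|\ls\frac2M.
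\end{equation}
Finally, let
$$F_j=\Pi_jf_jW_{j-1}:L_{j-1}\to L_j,\qquad G_j=W_{j-1}g_j:L_j\to L_{j-1}.$$
Then $\|F_j\|\ls1$ and $\|G_j\|\ls2$. Since $W_{j-1}$ does not involve the $j$-th coordinate, $F_jG_j=B_j$.

\begin{proposition}\label{prop:proj}
There is a projection $P$ of rank $n_0$ on $L=L_0\oplus\dots\oplus L_m$, with $\|P\|\ls10$, whose kernel is $13$-isomorphic to $L'=L_1\oplus\dots\oplus L_m$, and such that
\begin{equation}\label{eq:top}
\|PW_mz-W_mz\|\ls\|z\|/100\qquad\text{for all }z\in L_m.
\end{equation}
\end{proposition}

\begin{proof}
Define $\partial:L\to L'$ and $Q:L'\to L$ on the summands by
$$\partial y=F_{j+1}y-(I-B_j)y,\qquad Qz=G_jz-(I-V_j)z\qquad(y,z\in L_j),$$
with the conventions $B_0=V_0=I$ and $F_{m+1}=0$. Then $\|\partial\|\ls3$ and $\|Q\|\ls4$. For $z\in L_j$, $j\gr1$, the identity $F_jG_j=B_j$ gives
$$\partial Qz-z=-(I-B_{j-1})G_jz-(I-B_j)V_jz-F_{j+1}(I-V_j)z.$$
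By \eqref{eq:tele}, $\|\partial Q-I\|\ls4/M^2+4/M<1/24$. So $\partial Q$ is invertible, with $\|(\partial Q)^{-1}-I\|\ls1/23$, and
$$P=I-Q(\partial Q)^{-1}\partial$$
is a projection onto $\ker\partial$. Its rank is $\dim L-\dim L'=n_0$. Its kernel is $Q(L')$, and $Q$ has the left inverse $(\partial Q)^{-1}\partial$. Hence $d(\ker P,L')\ls12\cdot24/23<13$.

For $y\in L_j$ we have
$$(I-Q\partial)y=B_jy+V_j(I-B_j)y+G_j(I-B_j)y-G_{j+1}F_{j+1}y+(I-V_{j+1})F_{j+1}y,$$
where the terms containing $I-B_0$ or $F_{m+1}$ are absent. Thus $\|I-Q\partial\|\ls1+2/M+4+2+2$, and $\|P\|\ls9.02+12/23<10$. Lastly, $\|\partial W_mz\|\ls2M^{-2}\|z\|$ for $z\in L_m$, which gives \eqref{eq:top}.
\end{proof}

Write $S=\Gamma^m\times\Omega$, so that $L_m=\ell_1(S)$. By \eqref{eq:top}, the range of $P$ almost contains the vectors $W_me_v$, $v\in S$. We next show that many vectors are needed to generate them.

\begin{proposition}\label{prop:width}
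There is an absolute constant $q_0$ such that the following holds for $q\gr q_0$. Let $y_1,\dots,y_h$ lie in the unit ball of $L_m$, and suppose that each $W_me_v$, $v\in S$, is within distance $1/2$ of $2^{m/8-3}\absconv\{y_1,\dots,y_h\}$. Then $h\gr q^{m/4}n_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a random walk.} By induction, $W_j$ is a convex combination of products of $A_1,\dots,A_j$, each with at most $(2M^2)^j-1$ factors. Choose one of the products in $W_m$ at random, with probability equal to its coefficient. Independently, choose a uniform starting point $v\in S$. Perform one step for each factor, in the order in which the factors act. The step for $A_j$ replaces the $j$-th coordinate $x_j$ by $y$ with probability $|T(y,x_j)|$, and moves along the edge of $\Omega$ labelled $(j,y)$. Let $u$ be the final point, $\nu$ the law of $(v,u)$, and $\mathcal E\subseteq S\times S$ the support of $\nu$.

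By \eqref{eq:unique}, the pair $(v,u)$ determines the path in $\Omega$. Its labels, together with $v$, determine every step. So all contributions to a given entry of $W_m$ have the same sign, and
\begin{equation}\label{eq:nocancel}
|W_m(u,v)|=|S|\,\nu(v,u).
\end{equation}

\emph{Step 2: product measures.} Put $\varepsilon=2^{-m/8}$ and
$$\tau=2(\ell+1)^3\varepsilon^{-4}(4\Lambda)^mq^{-3m/2}|\Omega|^{-1}.$$
We claim that for any probability measures $\alpha,\beta$ on $S$ there is $\mathcal B\subseteq\mathcal E$ with
\begin{equation}\label{eq:claim}
\nu(\mathcal B)\ls\tau,\qquad(\alpha\otimes\beta)(\mathcal E\setminus\mathcal B)\ls2\varepsilon.
\end{equation}

Let $\Delta$ be given by Lemma \ref{lem:graph} for the marginals of $\alpha,\beta$ on $\Omega$. For $\zeta\in\Delta$ put
\begin{align*}
U_\zeta&=\{(x,\omega)\in S:(\omega,\zeta)\text{ is linked and }[\omega,\zeta]\cap\Delta=\{\zeta\}\},\\
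U_\zeta'&=\{(x',\omega')\in S:(\zeta,\omega')\text{ is linked}\}.
\end{align*}
A pair in $U_\zeta\times U'_\zeta$ is joined by a directed path of length at most $2\ell$ whose first vertex in $\Delta$ is $\zeta$. So by \eqref{eq:unique} these rectangles are pairwise disjoint. They cover $\mathcal E$ up to a set of $\alpha\otimes\beta$-measure at most $\varepsilon$.

Define $a_\zeta:U_\zeta\to\Gamma^m$ and $b_\zeta:U'_\zeta\to(\Gamma')^m$ as follows.
\begin{itemize}
\item The $j$-th coordinate of $a_\zeta(x,\omega)$ is $y$ if $(j,y)$ is the last label with index $j$ on $[\omega,\zeta]$. It is $x_j$ if there is no such label.
\item The $j$-th coordinate of $b_\zeta(x',\omega')$ is $(y,1)$ if $(j,y)$ is the first label with index $j$ on $[\zeta,\omega']$. It is $(x_j',0)$ if there is no such label.
\end{itemize}
Let $(v,u)\in\mathcal E\cap(U_\zeta\times U_\zeta')$. By \eqref{eq:unique}, the walk from $v$ to $u$ visits $\zeta$, and $a_\zeta(v)$ lists its coordinates at that time. The $j$-th coordinate of $b_\zeta(u)$ records the outcome of the next step with index $j$, or the present value if no such step remains. Hence $(a_\zeta(v),b_\zeta(u))\in\Sigma^m$.

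If $\alpha(U_\zeta)\beta(U'_\zeta)>0$, apply Lemma \ref{lem:product} to the images of $\alpha(\,\cdot\mid U_\zeta)$ and $\beta(\,\cdot\mid U_\zeta')$ under $a_\zeta$ and $b_\zeta$, and call the resulting set $Z_\zeta$. Otherwise put $Z_\zeta=\emptyset$. Let
$$\mathcal B=\bigcup_{\zeta\in\Delta}\big\{(v,u)\in\mathcal E\cap(U_\zeta\times U_\zeta'):(a_\zeta(v),b_\zeta(u))\in Z_\zeta\big\}.$$
Since the rectangles are disjoint,
$$(\alpha\otimes\beta)(\mathcal E\setminus\mathcal B)\ls\varepsilon+\varepsilon\sum_{\zeta\in\Delta}\alpha(U_\zeta)\beta(U_\zeta')\ls2\varepsilon.$$

To estimate $\nu(\mathcal B)$, condition on the chosen product and fix one of the at most $\ell+1$ times. The $m$ coordinates in $\Gamma$ perform independent Markov chains, and each stays uniformly distributed because $(|T(y,x)|)$ is doubly stochastic. Given these chains, the current vertex is the image of the initial one under a permutation of $\Omega$. So it is uniform and independent of the chains. The $m$ pairs consisting of a current value and the corresponding record are independent, and the law of each is the restriction of $\rho$ to one of the two types. Therefore
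$$\nu(\mathcal B)\ls(\ell+1)\sum_{\zeta\in\Delta}\frac{\rho^{\otimes m}(Z_\zeta)}{|\Omega|}\ls\tau,$$
and \eqref{eq:claim} is proved.

\emph{Step 3: counting.} Choose coefficients $c_i(v)$ with
$$\sum_i|c_i(v)|\ls\frac1{8\varepsilon},\qquad\Big\|W_me_v-\sum_ic_i(v)y_i\Big\|\ls\frac12.$$
Choose probability measures $\alpha_i,\beta_i$ on $S$ with $|c_i|=\|c_i\|_1\alpha_i$ and $|y_i|\ls\beta_i$, and let $\mathcal B_i$ be given by \eqref{eq:claim}. For $\mathcal G=\mathcal E\setminus\bigcup_i\mathcal B_i$ we obtain from \eqref{eq:nocancel}
$$|S|\,\nu(\mathcal G)=\sum_{(v,u)\in\mathcal G}|W_m(u,v)|
\ls\frac{|S|}2+\sum_i\|c_i\|_1(\alpha_i\otimes\beta_i)(\mathcal G)\ls\frac{|S|}2+\frac{|S|}4.$$
Hence $h\tau\gr1/4$, that is,
$$\frac h{n_0}\gr\frac{q^{m/2}}{8\,(2M^2)^{3m}\,2^{m/2}\,(8\Lambda)^m}\gr\Big(\frac{\sqrt q}{C_0\Lambda}\Big)^m.$$
Since $\Lambda\ls C(\log q)^2$, this is at least $q^{m/4}$ when $q$ exceeds an absolute constant.
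\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=8\lceil\log_2(16K)\rceil$, and let $q$ be the largest power of $2$ with $2q^m\ls R$. If $C$ is large enough, then $q\gr\max\{q_0,4\}$, and so
$$R<2(2q)^m\ls q^{2m}.$$
Both $m$ and $\ell$ are bounded by a fixed power of $K$. Thus for the graph in \eqref{eq:size} we have $(2q)^m|\Omega|\ls R^{K^C}\ls n$. Taking a suitable number of disjoint copies, we arrange that $n/2<n_0\ls n$.

Let $X_0$ be the range of the projection $P$ in Proposition \ref{prop:proj}. Suppose that $B_{X_0}\subseteq K\absconv\{x_1,\dots,x_h\}$ with $x_i\in B_{X_0}$, and let $y_i$ be the component of $x_i$ in $L_m$. By \eqref{eq:top}, $\|PW_me_v\|\ls2$, and $W_me_v$ is within distance $1/100$ of $2K\absconv\{y_1,\dots,y_h\}$. Since $2K\ls2^{m/8-3}$, Proposition \ref{prop:width} yields
$$h(X_0,K)\gr q^{m/4}n_0\gr R^{1/8}n/2\gr R^{1/9}n,$$
provided that $C\gr72$.

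Extend $P$ by the identity to $L\oplus\ell_1^{n-n_0}$. This space is $\ell_1^N$ with $N\ls2q^mn_0+n-n_0\ls Rn$. The norm is still at most $10$ and the kernel is unchanged. The range $X=X_0\oplus\ell_1^{n-n_0}$ has dimension $n$, and projecting onto $X_0$ shows that $h(X,K)\gr h(X_0,K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $C$ be the constant of Theorem \ref{thm:main}. For (i) take $R=1/\delta$, $K=R^{1/C}$ and $n$ large. For (ii) take $K=(\log n)^c$ and $R=K^C$, with $c$ small. For (iii) take $R=n^{K^{-C}}$. In the last two cases put $E=X^*$, use \S2.1, and adjust the constants.
\end{proof}

\section{On the dependence on $K$ in Theorem \ref{thm:main}}

\noindent{\bf\S1.} Theorem \ref{thm:main} allows $R$ to be a power of $n$, with an exponent which tends to $0$ as $K\to\infty$. A restriction of this kind is necessary.

\begin{theorem}\label{thm:upper}
Let $E$ be an $n$-dimensional normed space, $\lambda=\lambda(E)$, and let $r\gr1$ be an integer. Then for some $N\ls C\lambda^4n^{1+1/r}\log(2n)$ there are operators $u:E\to\ell_\infty^N$ and $v:\ell_\infty^N\to E$ with $vu=I_E$ and $\|u\|\|v\|\ls(C\lambda)^{2r+2}$.
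\end{theorem}

We use the empirical method of Schechtman \cite{Sc} and of Bourgain, Lindenstrauss and Milman \cite{BLM}, after a change of density in the manner of Johnson and Jones \cite{JJ}. The sampling error will be small only in the Euclidean norm, and a Neumann series will correct it.

We need the matrix Bernstein inequality \cite{Tr}. Let $Y_1,\dots,Y_N$ be independent copies of a centered $n\times n$ random matrix $Y$ with $\|Y\|\ls b$ and $\|\mathbb EYY^*\|,\|\mathbb EY^*Y\|\ls\sigma^2$, in the Euclidean operator norm. Then
\begin{equation}\label{eq:bern}
\mathbb P\Big(\Big\|\frac1N\sum_iY_i\Big\|\gr\varepsilon\Big)\ls2n\exp\Big(-\frac{N\varepsilon^2}{2\sigma^2+2b\varepsilon/3}\Big).
\end{equation}

\begin{lemma}\label{lem:sample}
Let $P$ be a projection of norm at most $\lambda$ from $\ell_1^D$ onto an $n$-dimensional subspace $X$, and let $N\gr C\lambda^4n^{1+1/r}\log(2n)$.
\begin{itemize}
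\item[\rm(i)] If $r=1$, then $I_X$ factors through $\ell_1^N$ with constant at most $8\lambda$.
\item[\rm(ii)] If $N\gr Cn\log(2D)$, then $I_X$ factors through $\ell_1^N$ with constant at most $2(1+2\lambda^2)^r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_n$ be an Auerbach basis of $X$ and put $\mu_0=\frac1n\sum_i|z_i|$. Then $|x|\ls n\|x\|\mu_0$ coordinatewise for $x\in X$. Let $|P|$ be the matrix of the absolute values of the entries of $P$, and let $\mu$ be the probability vector proportional to $\sum_{t\gr0}(2\lambda)^{-t}|P|^t\mu_0$. Then $\mu\gr\mu_0/2$ and $|P|\mu\ls2\lambda\mu$.

Discard the coordinates where $\mu$ vanishes and pass to $L_1(\mu)$ by the isometry $x\mapsto x/\mu$. Now $\|x\|_\infty\ls2n\|x\|_1$ on $X$, and so
\begin{equation}\label{eq:12}
\|x\|_1\ls\|x\|_2\ls\sqrt{2n}\,\|x\|_1\qquad(x\in X).
\end{equation}
The projection has a kernel $\kappa$ with $\kappa(\cdot,t)\in X$ and
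$$\int|\kappa(s,t)|\,d\mu(s)\ls\lambda,\qquad\int|\kappa(s,t)|\,d\mu(t)\ls2\lambda,\qquad|\kappa|\ls2n\lambda.$$
Thus its norm on $L_2(\mu)$ is at most $\sqrt2\lambda$. Moreover, $\|\kappa(\cdot,t)\|_2^2\ls2n\lambda^2$ and $\|\kappa(t,\cdot)\|_2^2\ls4n\lambda^2$.

On the Euclidean space $(X,\|\cdot\|_2)$ consider the operator
$$Z_tx=x(t)\kappa(\cdot,t)=\langle x,\kappa(t,\cdot)\rangle\,\kappa(\cdot,t),$$
where $t$ has law $\mu$. The preceding estimates give
$$\mathbb EZ_t=I_X,\qquad\|Z_t\|\ls3n\lambda^2,\qquad\|\mathbb EZ_t^*Z_t\|\ls2n\lambda^2,\qquad\|\mathbb EZ_tZ_t^*\|\ls8n\lambda^4.$$
Take independent points $t_1,\dots,t_N$ with law $\mu$. Define $F:X\to\ell_1^N$ and $G:\ell_1^N\to X$ by $Fx=(x(t_i)/N)_i$ and $Ge_i=\kappa(\cdot,t_i)$. Then $\|G\|\ls\lambda$ and $GF=\frac1N\sum_iZ_{t_i}$. By \eqref{eq:bern}, with probability at least $3/4$ the Euclidean norm of $J=I_X-GF$ is at most $n^{-1/(2r)}/3$. In that case \eqref{eq:12} gives, in the norm of $X$,
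$$\|J^r\|\ls\sqrt2\cdot3^{-r}<1/2.$$

For a fixed $x\in B_X$, the variables $|x(t_i)|$ lie in $[0,2n]$ and have mean at most $1$. By Chernoff's inequality,
\begin{equation}\label{eq:chernoff}
\mathbb P(\|Fx\|>2)\ls e^{-N/(6n)}.
\end{equation}

In case (i), apply \eqref{eq:chernoff} to a $1/2$-net of $B_X$ with at most $5^n$ points. With positive probability we have both $\|F\|\ls4$ and $\|(GF)^{-1}\|\ls2$. The factorization $I_X=\big((GF)^{-1}G\big)F$ then has constant at most $8\lambda$.

In case (ii), apply \eqref{eq:chernoff} to the at most $D$ points $\kappa(\cdot,t)/\lambda$. Since $x=\int x(t)\kappa(\cdot,t)\,d\mu(t)$ for $x\in X$, with positive probability we have both $\|F\|\ls2\lambda$ and $\|J^r\|<1/2$. Then
$$(GF)^{-1}=(I_X-J^r)^{-1}\sum_{i<r}J^i,\qquad\|J\|\ls1+2\lambda^2.$$
The same factorization has constant at most $4\lambda^2\sum_{i<r}(1+2\lambda^2)^i\ls2(1+2\lambda^2)^r$.
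\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
A space whose identity factors through $\ell_1^D$ with constant $a$ is $a$-isomorphic to an $a$-complemented subspace of $\ell_1^D$. By \S2.1, this applies to $E^*$ with $a=2\lambda$. Lemma \ref{lem:sample}(i) then shows that $E^*$ is $32\lambda^2$-isomorphic to a $16\lambda$-complemented subspace of $\ell_1^D$ with $D\ls C\lambda^4n^2\log(2n)$. As $\lambda\ls n$, we have $\log(2D)\ls C\log(2n)$. Apply Lemma \ref{lem:sample}(ii) to this subspace and pass to the adjoint operators.
\end{proof}

\noindent{\bf\S2.} Let $N(n,K)$ be the least $N$ such that every $n$-dimensional space $E$ with $\lambda(E)\ls10$ is $K$-isomorphic to a subspace of $\ell_\infty^N$. By Corollary \ref{cor:main}(iii) and Theorem \ref{thm:upper}, for each $K\gr C$ and all sufficiently large $n$,
$$n^{1+K^{-C}}\ls N(n,K)\ls n^{1+C/\log K}.$$
We do not know which exponent is closer to the truth. In our construction the loss comes from the length $\ell$ of the walk, which is exponential in the number of stages.

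We have not tried to optimize the constant $10$. Together with \cite{DL}, Corollary \ref{cor:main}(ii) shows that the supremum of those $\lambda$ for which the $P_\lambda$ problem has a positive answer lies between $22/21$ and $10$.

\end{document}
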